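# A polynomial-time approximation scheme for Nash equilibria in games with many players

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time approximation scheme (PTAS) for Nash equilibria in normal-form games with any number of players and a bounded number of actions. The running time is $N^{O(\log(1/\varepsilon))}$, where $N$ is the size of the payoff table. The best previous bound, for fixed $\varepsilon$, was $N^{O(\log\log\log N)}$. For games with $m$ actions per player we also give a randomized algorithm with running time $N^{O(\log m\log\log m/\varepsilon^2)}$. Up to the $\log\log m$ factor, this extends the two-player bound of Lipton, Markakis and Mehta to any number of players. Finally, we show that the coarsest uniform grid that always contains an approximate equilibrium has denominator $\Theta(\sqrt{\log n})$, so searching a uniform grid cannot give a PTAS.

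## 1. Introduction

A game has $n$ players, $m\ge2$ actions per player, and payoffs $u_i:[m]^n\to[0,1]$. Its size is $N=nm^n$. For a mixed profile $x$, write $y_{ia}(x)=u_i(a,x_{-i})$. The profile $x$ is

- an *$\varepsilon$-Nash equilibrium* ($\varepsilon$-NE) if $y_{ia}(x)\le u_i(x)+\varepsilon$ for all $i,a$;
- an *$\varepsilon$-well-supported* equilibrium, a stronger notion, if $x_{ia}>0$ implies $y_{ia}(x)\ge\max_b y_{ib}(x)-\varepsilon$;
- *$k$-uniform* if all its probabilities are multiples of $1/k$.

Throughout, $0<\varepsilon\le1/2$ and logarithms are natural. Running times omit a factor polynomial in the bit length of a payoff.

### Previous results

Lipton, Markakis and Mehta [LMM] compute an $\varepsilon$-NE of a two-player game in time $N^{O(\log m/\varepsilon^2)}$. Babichenko, Barman and Peretz [BP, BBP] showed that every game has a $k$-uniform $\varepsilon$-NE with $k=O(\log(nm/\varepsilon)/\varepsilon^2)$. For fixed $\varepsilon$, exhaustive search then takes time $N^{O(\log m+\log n)}$, and time $N^{O(\log\log\log N)}$ when $m$ is also fixed. To our knowledge these have remained the best bounds, even for $m=2$.

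Babichenko and Peretz [BP] asked whether $k$ can be taken independent of $n$, noting that this would give a polynomial-time algorithm for two-action games. The question recurs in [BBP] and [AB]. Arieli and Babichenko [AB] obtained constant $k$ and polynomial time for *weak* equilibria, in which a constant fraction of the players may have arbitrary regret.

Rubinstein [R] proved that, for some constant $\varepsilon$, two-action games require $N^{\Omega(1)}$ payoff queries. He also proved that two-player games require time $N^{\log^{1-o(1)}m}$ under the exponential time hypothesis for PPAD. Under the same hypothesis, Deng, Li, Wang and Zhang [DLWZ] showed that when $m$ is unbounded, no constant $\varepsilon<1$ is achievable in polynomial time for all numbers of players. These results leave open whether a PTAS exists for bounded $m$.

### New results

Give each player a full binary tree of depth $\lceil\log_2m\rceil$ whose $m$ leaves are her actions. Number the internal nodes of all the trees $1,\dots,d$, where $d=n(m-1)$. A vector $p\in[0,1]^d$ defines a mixed profile: each player walks down her tree, turning right at node $j$ with probability $p_j$. For $m=2$, $p_j$ is just the probability that player $j$ uses her second action.

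**Theorem 1 (deterministic PTAS).** *There is an absolute constant $C$ with the following property. For every prime $q\ge(C/\varepsilon)^d$ there is $g\in\{1,\dots,q-1\}$ such that every $n$-player $m$-action game has an $\varepsilon$-NE among the $q$ profiles*
$$p_j=\sin^2\!\big(\pi h g^{j-1}/q\big)\quad(j\in[d]),\qquad h=0,\dots,q-1 .$$
*Consequently an $\varepsilon$-NE can be computed deterministically in time $(1/\varepsilon)^{O(nm)}$. For fixed $m$ this is $N^{O(\log(1/\varepsilon))}$.*

Together with Rubinstein's query bound, this shows that the complexity is $N^{\Theta(1)}$ for fixed $m$ and small fixed $\varepsilon$. For $m=2$ and even $n$, the length of the list is optimal up to the value of $C$ (Remark 8).

**Theorem 2 (any number of actions).** *There is a randomized procedure, running in time $\mathrm{poly}(N,1/\varepsilon)$, that outputs an $\varepsilon$-well-supported equilibrium with probability at least*
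$$\exp\!\big(-O(n\log^2m\,\log\log(4m)/\varepsilon^2)\big).$$
*Hence a Las Vegas algorithm finds one in expected time $N^{O(\log m\,\log\log(4m)/\varepsilon^2)}$.*

The exponent does not depend on $n$. Improving it by more than the $\log\log$ factor would improve on [LMM] for two players.

**Theorem 3 (the optimal grid).**

1. *Every game has a $k$-uniform $\varepsilon$-NE for every integer $k\ge6m\varepsilon^{-3/2}\sqrt{\log(nm)}$.*
2. *There is $c>0$ such that, for all $m\ge 2$ and all large $n$, some game has no $\frac18$-NE whose probabilities are all fractions with denominators at most $c\sqrt{\log n}$.*

So for fixed $m$ and $\varepsilon\le1/8$, the optimal $k$ is $\Theta(\sqrt{\log n})$. This answers Question 2 of [BBP] for Nash equilibria. It also answers both closing questions of [BP] in the negative.

### Ideas and credit

The sampling method rounds an exact equilibrium and takes a union bound over the players, which makes the exponent grow with $n$. For Theorems 1 and 2 we instead prove quantitative fixed-point theorems, which say that the set of approximate equilibria is large.

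For Theorem 1 we show that this set supports a function of small Dirichlet energy. We then show that it must meet every sufficiently accurate quadrature rule. The first step uses Witten's deformation of the Dirac operator [W]. It is inspired by the Dirac-operator proof of Gromov's cube inequality [WXY] and its spectral version [HKKZ], but we give a direct proof. The second step uses Korobov's lattice rules [K] and a separation argument of Davis and Kahan [DK].

For Theorem 2 we count equilibria of a randomly perturbed game by the area formula, in the spirit of the Kac–Rice method (compare [M]). We compare this count with a version of stochastic fictitious play [FK].

The lower bound in Theorem 3 builds on the observing players of [AB], who used them to exclude grid equilibria *adjacent to an exact equilibrium*. We add feedback from the observers, using majority voting as in [CCT].

## 2. A gradient bound

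Let $F$ be the multilinear extension of a real function $f$ on pure profiles. At a mixed profile $x$, put $F_i(a)=F(a,x_{-i})-F(x)$. If $A\sim x$, then the variables $F_i(A_i)$ are the projections of $f(A)-\mathbb Ef$ onto mutually orthogonal subspaces. Bessel's inequality gives
$$\sum_{i,a}x_{ia}F_i(a)^2\le\operatorname{Var}f(A).\tag{1}$$

**Lemma 4.**

(a) *Suppose $f:\{0,1\}^d\to[-1,1]$, and bit $j$ equals $1$ with probability $p_j=\sin^2(\theta_j/2)$. Then $|\nabla_\theta F|\le1$.*

(b) *Suppose $f:[m]^n\to[0,1]$ and $x_{ia}=z_{ia}^2$, where each $z_i$ lies on a unit sphere. Then the gradient of $F$ on the product of spheres has norm at most $1$.*

*Proof.* In (a), $(\partial F/\partial\theta_j)^2=p_j(1-p_j)(F_j(1)-F_j(0))^2=\mathbb EF_j(A_j)^2$, and $\operatorname{Var}f\le1$. In (b), the gradient has coordinates $2z_{ia}F_i(a)$, and $\operatorname{Var}f\le1/4$. Now apply (1). ∎

## 3. Proof of Theorem 1

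### 3.1 A hitting statement

Let $f_1,\dots,f_d:\{0,1\}^d\to[-1,1]$, where $f_j$ does not depend on bit $j$. For $\theta\in\mathbb R^d$, let $A_1,\dots,A_d$ be independent bits with means $p_j=\sin^2(\theta_j/2)$. Define the *regrets*
$$r_j^+(\theta)=\mathbb E[(1-A_j)f_j]=(1-p_j)\,\mathbb Ef_j,\qquad r_j^-(\theta)=\mathbb E[-A_jf_j]=-p_j\,\mathbb Ef_j .$$
They have three properties.

- **(R1)** Each regret $r$ satisfies $|r|\le1$ and, by Lemma 4(a), $|\nabla r|\le1$.
- **(R2)** Each regret is a multilinear polynomial in $\cos\theta_1,\dots,\cos\theta_d$.
- **(R3)** We have $r_j^+r_j^-\le0$. Moreover $r_j^-=0$ when $\theta_j=0$, and $r_j^+=0$ when $\theta_j=\pi$.

Call a finite nonempty multiset $P\subset\mathbb R^d$ *$\rho$-exact* if
$$\sum_{\theta\in P}e^{\mathrm i\langle\xi,\theta\rangle}=0\qquad\text{for all }\xi\in\mathbb Z^d\text{ with }0<|\xi|\le\rho .$$
Here $|\xi|$ is the Euclidean norm.

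**Proposition 5.** *There is an absolute constant $C_1$ such that the following holds. Let $\delta_1,\dots,\delta_d\in(0,1]$ and $\Lambda=(\sum_j\delta_j^{-2})^{1/2}$. Every $C_1\Lambda$-exact multiset contains a point at which $r_j^+\le2\delta_j$ and $r_j^-\le2\delta_j$ for all $j$.*

We prove this in §§3.2–3.4 and deduce Theorem 1 in §3.5.

### 3.2 The Dirac operator on a cube

Let $W$ be the Euclidean space with orthonormal basis $\{v_S:S\subseteq[d]\}$. Define
$$e_jv_S=(-1)^{|S\cap[j-1]|}v_{S\cup\{j\}}\ \text{ if }j\notin S,\qquad e_jv_S=0\ \text{ if }j\in S.$$
Then $e_je_k+e_ke_j=0$ and $e_je_k^*+e_k^*e_j=\mathbf 1_{j=k}I$. Put $c_j=e_j-e_j^*$ and $\gamma_j=e_j+e_j^*$. These $2d$ matrices anticommute pairwise, and
$$c_j^*=-c_j,\qquad c_j^2=-I,\qquad\gamma_j^*=\gamma_j,\qquad\gamma_j^2=I.$$
In particular, for $w\in\mathbb R^d$ the matrix $c(w)=\sum_jw_jc_j$ has norm $|w|$.

Let $Q=[0,\pi]^d$ carry the uniform probability measure, and let $H=L^2(Q;W)$. The sine and cosine systems are each complete on $[0,\pi]$, so $H$ has the orthogonal basis
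$$\omega_{\ell,S}(\theta)=\prod_{j\in S}\sin(\ell_j\theta_j)\prod_{j\notin S}\cos(\ell_j\theta_j)\;v_S,\qquad\ell\in\mathbb Z_{\ge0}^d,\quad S\subseteq\operatorname{supp}\ell .$$
Let $E_\ell$ be the span of the $\omega_{\ell,S}$ with a given $\ell$. Let $H_L=\bigoplus_{|\ell|\le L}E_\ell$, let $\Pi_L$ be the orthogonal projection onto $H_L$, and let $H_{\rm fin}=\bigcup_LH_L$.

Define $D=\sum_jc_j\partial_j$ on $H_{\rm fin}$. If $\ell_j=0$, then $\partial_j\omega_{\ell,S}=0$. Otherwise
$$c_j\partial_j\,\omega_{\ell,S}=-(-1)^{|S\cap[j-1]|}\,\ell_j\,\omega_{\ell,S\triangle\{j\}} .$$
Thus $D$ preserves $E_\ell$ and is symmetric on it, and $D^2=-\sum_j\partial_j^2$ equals $|\ell|^2$ there. So $D$ extends to a self-adjoint operator with
$$\|D\phi\|^2=\sum_\ell|\ell|^2\|\phi_\ell\|^2,$$
where $\phi_\ell$ is the component of $\phi$ in $E_\ell$. It follows that $\{\phi:\|\phi\|=1,\ \|D\phi\|\le t\}$ is compact in $H$ for every $t$.

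### 3.3 A spectral form of Brouwer's theorem

**Lemma 6.** *Let $b:Q\to\mathbb R^d$ be Lipschitz, with $b_j\ge0$ on $\{\theta_j=0\}$ and $b_j\le0$ on $\{\theta_j=\pi\}$. For every $\eta>0$ there is a unit vector $\phi\in H_{\rm fin}$ with*
$$\|D\phi\|^2+\int_Q\sum_j\big(b_j^2-|\nabla b_j|\big)|\phi|^2\le\eta.\tag{2}$$

*Proof.* Let $B$ be pointwise multiplication by $\sum_jb_j\gamma_j$. It is a bounded operator, and $|B\phi|^2=|b|^2|\phi|^2$ pointwise.

*Step 1: $\|(D-B)\phi\|$ can be made arbitrarily small.* Call $\phi$ *even* if it involves only the $v_S$ with $|S|$ even, and define *odd* likewise. Both $D$ and $B$ reverse parity, and $\Pi_L$ preserves it.

For $\ell\ne0$, the even and odd parts of $E_\ell$ have the same dimension. The space $E_0$ is one-dimensional and even. So the even part of $H_L$ has larger dimension than the odd part, and there is an even unit vector $\phi^L\in H_L$ with
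$$\Pi_L(D-B)\phi^L=0,\qquad\text{that is,}\qquad D\phi^L=\Pi_LB\phi^L .$$
In particular $\|D\phi^L\|\le\|B\|$. By compactness, $\phi^L$ converges to some $\phi^\infty$ along a sequence $L\to\infty$. Along this sequence,
$$\|(D-B)\phi^L\|=\|(I-\Pi_L)B\phi^L\|\le\|(I-\Pi_L)B\phi^\infty\|+\|B\|\,\|\phi^L-\phi^\infty\|\to0 .$$

*Step 2: for $\phi\in H_{\rm fin}$, the left side of (2) is at most $\|(D-B)\phi\|^2$.* Put $\kappa_{kj}=\langle\phi,c_k\gamma_j\phi\rangle_W$. The matrix $c_k\gamma_j$ is symmetric, so pointwise
$$-2\langle D\phi,B\phi\rangle_W=2\sum_{j,k}b_j\langle\partial_k\phi,c_k\gamma_j\phi\rangle_W=\sum_{j,k}b_j\,\partial_k\kappa_{kj}.$$

We integrate by parts. On a face $\theta_k\in\{0,\pi\}$, the components of $\phi$ with $k\in S$ vanish. There $e_k^*\phi=0$, so $c_k\phi=\gamma_k\phi$ and
$$\kappa_{kj}=-\langle\gamma_k\phi,\gamma_j\phi\rangle_W=-\mathbf 1_{j=k}|\phi|^2 .$$
The boundary contribution is therefore a positive multiple of
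$$\sum_j\Big(\int_{\theta_j=0}b_j|\phi|^2-\int_{\theta_j=\pi}b_j|\phi|^2\Big)\ge0 .$$
The interior contribution is
$$-\int_Q\sum_j\langle\phi,c(\nabla b_j)\gamma_j\phi\rangle_W\ge-\int_Q\sum_j|\nabla b_j|\,|\phi|^2 .$$
Adding $\|D\phi\|^2+\|B\phi\|^2$ completes Step 2. ∎

**Lemma 7.** *Let $\Omega=\{\theta\in Q:r_j^\pm(\theta)\le\delta_j\text{ for all }j\text{ and both signs}\}$. There is a unit vector $\phi\in H$ that vanishes outside $\Omega$ and satisfies $\|D\phi\|\le\pi\Lambda$.*

*Proof.* Let $\alpha_j=\pi/\delta_j$ and $M>0$. Define the Lipschitz function
$$\psi_j(t)=\begin{cases}0&t\le0,\\ \min\{M,\ \alpha_j\tan(\alpha_jt/2)\}&0<t<\delta_j,\\ M&t\ge\delta_j.\end{cases}$$
Where $0<\psi_j<M$, we have $\psi_j'=(\alpha_j^2+\psi_j^2)/2$.

Put $b_j=\psi_j(r_j^+)-\psi_j(r_j^-)$. By (R3), $b$ satisfies the boundary conditions of Lemma 6, and at each point at most one of the two terms of $b_j$ is nonzero. We claim that
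$$|\nabla b_j|\le(\alpha_j^2+b_j^2)/2\quad\text{almost everywhere.}$$
Where $0<|b_j|<M$, this follows from (R1) and the chain rule. On the level sets $b_j\in\{0,\pm M\}$, the gradient vanishes almost everywhere.

Since $\sum_j\alpha_j^2=\pi^2\Lambda^2$, Lemma 6 with $\eta=\pi^2\Lambda^2/2$ gives a unit vector $\phi^M$ with
$$\|D\phi^M\|^2+\tfrac12\int_Q|b|^2|\phi^M|^2\le\pi^2\Lambda^2 .$$
Outside $\Omega$ we have $|b|\ge M$, so $\int_{Q\setminus\Omega}|\phi^M|^2\le2\pi^2\Lambda^2/M^2$. By compactness, the $\phi^M$ have a limit point as $M\to\infty$. It has the required properties. ∎

### 3.4 Proof of Proposition 5

We smooth the function of Lemma 7 into a trigonometric polynomial and restrict it to $P$. We show that the restriction keeps most of its mass, and that little of this mass lies on points with a large regret.

Let $\chi(u)=\max\{0,1-u^2\}^2$, and write $\chi(u)=\int\hat\chi(t)e^{\mathrm itu}\,dt$. The function $\chi$ is $C^1$ with compact support, and $\chi''$ has bounded variation. Hence $\hat\chi(t)=O(|t|^{-3})$, and $C_0=\int|t\hat\chi(t)|\,dt$ is finite. Set
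$$R=4(\pi+C_0)\Lambda,\qquad C_1=16(\pi+C_0),\qquad K=\chi(D/R).$$
Then $R\ge\Lambda\ge\sqrt d$. The operator $K$ multiplies $E_\ell$ by $\chi(|\ell|/R)$, so it maps $H$ into $H_R$. Let $P$ be $4R$-exact; note that $4R=C_1\Lambda$.

**Smoothing nearly commutes with each regret.** Let $r$ be a regret, viewed as a multiplication operator. By (R2) and the product-to-sum formulas, $r$ changes each $\ell_j$ by at most $1$. So it maps $H_L$ into $H_{L+\sqrt d}$.

On $H_{\rm fin}$ we have $Dr-rD=c(\nabla r)$, which has norm at most $1$ by (R1). Complexify $H$ and differentiate $e^{\mathrm itD}re^{-\mathrm itD}$ on $H_{\rm fin}$. This gives $\|e^{\mathrm itD}r-re^{\mathrm itD}\|\le|t|$, and the bound extends to $H$ by density. Since $K=\int\hat\chi(t)e^{\mathrm itD/R}dt$, we obtain
$$\|rK-Kr\|\le C_0/R.\tag{3}$$

**Restriction to $P$ is an isometry on $H_{2R}$.** Give $P$ its uniform probability measure. Each $\phi\in H_{2R}$ is a trigonometric polynomial, defined on all of $\mathbb R^d$. The function $|\phi|^2$ is even in each variable, and its frequencies have norm at most $4R$. So its averages over $Q$ and over $P$ both equal its constant term.

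Define $T:H\to L^2(P;W)$ by $T\phi=(K\phi)|_P$. The operator $rK-Kr$ takes values in $H_{2R}$, so (3) gives
$$\|rT-Tr\|\le C_0/R.\tag{4}$$

**Little mass reaches large regrets.** Let $r=r_j^\pm$ and $\delta=\delta_j$, and put
$$X=\mathbf 1_{\{r>2\delta\}}\;T\;\mathbf 1_{\{r\le\delta\}} .$$
By (4), $\|(r+1)X-X(r+1)\|\le C_0/R$. We have $r+1>1+2\delta$ on $\{r>2\delta\}$, and $0\le r+1\le1+\delta$ on $\{r\le\delta\}$. Therefore
$$(1+2\delta)\|X\|\le\|(r+1)X\|\le(1+\delta)\|X\|+C_0/R,$$
which gives
$$\|X\|\le\frac{C_0}{R\delta}.\tag{5}$$

**Conclusion.** Take $\phi$ from Lemma 7. Since $\chi(u)^2\ge1-4u^2$,
$$\|T\phi\|^2=\|K\phi\|^2\ge1-4\|D\phi\|^2/R^2\ge3/4 .$$
Suppose that every point of $P$ violates some inequality $r_j^\pm\le2\delta_j$. Since $\phi$ vanishes outside $\Omega$, (5) gives
$$\|T\phi\|^2\le\sum_{j,\pm}\big\|\mathbf 1_{\{r_j^\pm>2\delta_j\}}T\phi\big\|^2\le\frac{2C_0^2\Lambda^2}{R^2}\le\frac18 .$$
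This is a contradiction. ∎

### 3.5 Completing the proof of Theorem 1

**From games to regrets.** Let bit $A_j$ give the turn at node $j$, with $1$ meaning right. For a node $v$ in player $i$'s tree, let $U_v(A)$ be her payoff when she starts walking at $v$ and all other players start at their roots. Put
$$f_j=U_{\mathrm{right}(j)}-U_{\mathrm{left}(j)} .$$
This function takes values in $[-1,1]$ and does not depend on $A_j$. Moreover
$$r_j^+=\mathbb EU_{\mathrm{right}(j)}-\mathbb EU_j,\qquad r_j^-=\mathbb EU_{\mathrm{left}(j)}-\mathbb EU_j .$$
By telescoping, $y_{ia}(x)-u_i(x)$ is a sum of regrets, one for each internal node on the path from the root to the leaf $a$.

Let $\mu=\lceil\log_2m\rceil$. For a node $j$ at depth $t\in\{0,\dots,\mu-1\}$, set $\delta_j=\frac{\varepsilon}{12}2^{-(\mu-t)/4}$. Along any path, the numbers $2\delta_j$ sum to at most $\frac\varepsilon6\sum_{s\ge1}2^{-s/4}<\varepsilon$. So the point given by Proposition 5 is an $\varepsilon$-NE. Since $2^\mu\le2(m-1)$,
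$$\Lambda^2\le\frac{144\,n}{\varepsilon^2}\sum_{t<\mu}2^t\,2^{(\mu-t)/2}\le\frac{700\,d}{\varepsilon^2}.$$
It therefore suffices to construct a $\kappa\sqrt d$-exact multiset, where $\kappa=\lceil27C_1/\varepsilon\rceil$.

**The lattice rule.** An integer vector $\xi$ with $|\xi|\le\kappa\sqrt d$ has $\ell_1$-norm at most $\kappa d$. The number of such vectors is at most
$$2^d\binom{d+\kappa d}{d}\le Z:=(2e(\kappa+1))^d .$$
For a suitable absolute constant $C$, every prime $q\ge(C/\varepsilon)^d$ satisfies $q>dZ>\kappa d$.

For each such $\xi\ne0$, the polynomial $\sum_j\xi_jt^{j-1}$ is then nonzero modulo $q$, so it has at most $d-1$ roots. Hence some $g\in\{1,\dots,q-1\}$ is a root of none of these polynomials. Summing geometric series shows that
$$P=\Big\{\frac{2\pi h}{q}\,(1,g,\dots,g^{d-1}):h=0,\dots,q-1\Big\}$$
is $\kappa\sqrt d$-exact. Its points give exactly the profiles in Theorem 1.

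**The algorithm.** Apply the above with $\varepsilon/2$ in place of $\varepsilon$. By Bertrand's postulate there is a suitable prime $q=O((2C/\varepsilon)^d)$, which we find by trial division. For each of the at most $q^2$ pairs $(g,h)$, approximate every player's strategy by a rational one within $\ell_1$-distance $\varepsilon/(2n)$. Then test exactly whether the result is an $\varepsilon$-NE. Rounding changes each deviation gain by at most $\varepsilon/2$, so some test succeeds. The total time is $q^2\,\mathrm{poly}(N,\log q)=(1/\varepsilon)^{O(nm)}$. ∎

**Remark 8.** For $m=2$ and even $n$, any list that contains an $\varepsilon$-NE of every game has at least $(36\varepsilon)^{-n}$ members.

To see this, pair up the players and choose $\alpha\in[\frac13,\frac23]^n$. In the pair $(1,2)$, let the advantages of the second action over the first be $G_1=p_2-\alpha_2$ and $G_2=\alpha_1-p_1$. Treat the other pairs in the same way. Since $\sum_{j=1,2}(\alpha_j-p_j)G_j=0$, the two players' best deviation gains sum to
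$$\sum_{j=1,2}\max_{t\in[0,1]}(t-\alpha_j)G_j\ge\tfrac13(|G_1|+|G_2|).$$
So every $\varepsilon$-NE satisfies $\|p-\alpha\|_\infty\le6\varepsilon$. Comparing volumes gives the claim.

## 4. Proof of Theorem 2

Let $\beta=\log(2m)/\varepsilon>1$. For $y\in\mathbb R^m$, define the logit response
$$\operatorname{logit}(y)_a=\frac{e^{\beta y_a}}{\sum_be^{\beta y_b}},$$
and put $\lambda_{ia}(x)=\operatorname{logit}(y_i(x))_a$. Let $\mathcal E$ be the set of $\varepsilon$-well-supported equilibria.

We describe profiles by *slots*. Given $s\in[m]^n$, player $i$ has $s_i$ slots. Slot $l$ holds an action $a_{il}\in[m]$ and a weight $p_{il}\ge0$, with $\sum_lp_{il}=1$. In the profile $x=x(\mathbf a,p)$, she draws a slot according to $p_i$ and plays its action.

By *random weights* we mean $p_{il}=z_{il}^2$, where the $z_i$ are independent and uniform on the unit spheres of $\mathbb R^{s_i}$. Taking expectation over random weights, define
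$$Z_s=\mathbb E_p\sum_{\mathbf a}\mathbf 1_{\mathcal E}(x)\prod_{i,l}\lambda_{i,a_{il}}(x),\qquad x=x(\mathbf a,p).$$

### 4.1 There are many approximate equilibria

**Lemma 9.** $\displaystyle\sum_{s\in[m]^n}Z_s\prod_i\big(13\beta/\sqrt{s_i}\big)^{s_i}\ge1 .$

*Proof.* Put $w_{ia}=\lambda_{ia}-\frac1{2m}$, so that $\sum_aw_{ia}=\frac12$. If $w_{ia}(x)>0$, then
$$e^{\beta(y_{ia}-\max_by_{ib})}\ge\lambda_{ia}>\tfrac1{2m},$$
so $a$ is an $\varepsilon$-best response at $x$.

*A covering.* Fix any $\xi\in(0,\infty)^{n\times m}$. By Kakutani's theorem, there is a profile $x$ in which each $x_i$ is supported on the maximizers of $a\mapsto w_{ia}(x)/\xi_{ia}$. The maximum is positive; call it $1/\tau_i$. Writing $S_i=\operatorname{supp}x_i$, we have
$$\xi_{ia}=\tau_iw_{ia}(x)\quad(a\in S_i),\qquad\xi_{ia}\ge\tau_i\max\{w_{ia}(x),0\}\quad(a\notin S_i).\tag{6}$$

Now fix nonempty sets $S=(S_i)$, with sizes $s_i$. Parametrize the profiles with these supports by $x_{ia}=z_{ia}^2$, where $z_i$ lies in the open positive orthant of the unit sphere of $\mathbb R^{S_i}$. Let $M_S$ be the open set of those $z$ for which $w_{ia}(x)>0$ for all $i$ and all $a\in S_i$. All the corresponding profiles lie in $\mathcal E$. Define
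$$\Phi_S:M_S\times(0,\infty)^n\to\mathbb R^{\sum_is_i},\qquad\Phi_S(z,\tau)=\big(\tau_iw_{ia}(x)\big)_{i\in[n],\,a\in S_i}.$$
This is a smooth map between manifolds of the same dimension.

Extend $\Phi_S$ by the identity on the remaining coordinates $(\xi_{ia})_{a\notin S_i}$, restricted to the ranges in (6). As $S$ varies, the images of the extended maps cover $(0,\infty)^{n\times m}$.

Integrate the probability density $e^{-\sum\xi_{ia}}$ over this covering. We use the area formula in the form $\int_{\Psi(U)}\rho\le\int_U(\rho\circ\Psi)\,|\det\Psi'|$ for $\rho\ge0$. Integrating out the remaining coordinates turns the density into $\exp(-\sum_i\tau_i\sum_a\max\{w_{ia},0\})$. Since $\sum_a\max\{w_{ia},0\}\ge\frac12$, we get
$$1\le\sum_S\int_{M_S}\int_{(0,\infty)^n}e^{-\sum_i\tau_i/2}\,|\det\Phi_S'|\,d\tau\,dz .\tag{7}$$

*The Jacobian.* By Lemma 4(b),
$$|\nabla_z\lambda_{ia}|=\beta\lambda_{ia}\Big|\nabla_zy_{ia}-\sum_b\lambda_{ib}\nabla_zy_{ib}\Big|\le2\beta\lambda_{ia}.$$
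Row $(i,a)$ of $\Phi_S'$ consists of $\tau_i\nabla_z\lambda_{ia}$, the entry $w_{ia}\in(0,\lambda_{ia})$ in the column of $\tau_i$, and zeros. Multiply the column of each $\tau_i$ by $\beta\tau_i$. Row $(i,a)$ then has norm at most $3\beta\tau_i\lambda_{ia}$. Hadamard's inequality and $\beta>1$ give
$$|\det\Phi_S'|\le\prod_i\Big[(3\beta)^{s_i}\,\tau_i^{s_i-1}\prod_{a\in S_i}\lambda_{ia}(x)\Big].$$

*The integrals.* For an integer $k\ge1$, we have $\int_0^\infty\tau^{k-1}e^{-\tau/2}d\tau=2^k(k-1)!$. The unit ball in $\mathbb R^k$ has volume at most $(2\pi e/k)^{k/2}$. So the positive orthant of its boundary sphere has area at most $2^{-k}k(2\pi e/k)^{k/2}$. Since $3\sqrt{2\pi e}<13$, (7) yields
$$1\le\sum_S\ \prod_i\Big[s_i!\,\big(13\beta/\sqrt{s_i}\big)^{s_i}\Big]\ \mathbb E\Big[\mathbf 1_{\mathcal E}(x)\prod_i\prod_{a\in S_i}\lambda_{ia}(x)\Big],$$
where $x_i$ has random weights on $S_i$.

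Random weights are exchangeable. So the factors $s_i!$ turn the sum over sets into a sum over ordered lists of distinct actions. Allowing repeated actions only adds nonnegative terms. ∎

### 4.2 The sampling procedure

In $Z_s$, the actions are weighted by the logit response to the very profile that they form. The procedure below breaks this circularity by estimating that profile from the slots already filled.

Let $t_0=\lceil\beta^2/\log(2m)\rceil$ and $t_1=\lceil\beta^2\rceil\ge t_0$.

1. Choose $s$ uniformly from $[m]^n$, and choose random weights $p$. All slots start empty.
2. In each round $t=0,\dots,t_1-1$, every player $i$ independently draws a slot $J_{it}\sim p_i$. If it is empty, she fills it with an action drawn from the distribution $\hat\lambda_i^t$ defined below. Let $A^t=(a_{i,J_{it}})_{i\in[n]}$.
3. Every player $i$ fills her remaining slots independently from $\hat\lambda_i^{t_1}$. Output $x(\mathbf a,p)$.

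For $t<t_0$, the distribution $\hat\lambda_i^t$ is uniform on $[m]$. For $t\ge t_0$,
$$\hat\lambda_i^t=\operatorname{logit}(\hat y_i^t),\qquad\hat y_{ia}^t=\frac1t\sum_{t'<t}u_i(a,A^{t'}_{-i}).$$

**The probability of a given output.** Fix $s$, $p$ and a complete list $\mathbf a$, and let $x=x(\mathbf a,p)$. Let $t(i,l)$ be the first round in which $J_{it}=l$, or $t_1$ if there is no such round. The array $J$ can be drawn in advance, so the chain rule gives
$$\Pr[\mathbf a\mid s,p]=\mathbb E_J\prod_{i,l}\hat\lambda_i^{t(i,l)}(a_{il}).\tag{8}$$
On the right side, $A^t$ and $\hat\lambda_i^t$ are computed from $J$ and the fixed list $\mathbf a$. Viewed as functions of $J$ in this way, they have two properties.

- The profiles $A^t$ are independent samples from $x$.
- The distributions $\hat\lambda_i^t$ depend only on the slot draws of players other than $i$. So they are independent of the times $t(i,l)$.

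For $t\ge t_0$, the first property gives $\mathbb E\hat y^t_{ib}=y_{ib}(x)$. By Hoeffding's lemma, it also gives $\mathbb Ee^{\beta\hat y^t_{ib}}\le e^{\beta y_{ib}(x)+\beta^2/(8t)}$. By Jensen's inequality,
$$\mathbb E\log\hat\lambda_i^t(a)\ge\beta y_{ia}(x)-\log\sum_b\mathbb Ee^{\beta\hat y_{ib}^t}\ge\log\lambda_{ia}(x)-\frac{\beta^2}{8t}.$$
Put $\Delta_t=\log m$ for $t<t_0$, and $\Delta_t=\beta^2/(8t)$ for $t\ge t_0$. Then for all $t\le t_1$ and all $a$,
$$\mathbb E\log\hat\lambda_i^t(a)\ge\log\lambda_{ia}(x)-\Delta_t.\tag{9}$$

A player fills at most one slot in each round $t<t_1$, and $\Delta_{t_1}\le1/8$. So $\sum_l\Delta_{t(i,l)}\le\Gamma+s_i/8$, where
$$\Gamma=\sum_{t<t_1}\Delta_t\le t_0\log m+\frac{\beta^2}8\Big(1+\log\frac{t_1}{t_0}\Big)=O\big(\beta^2\log\log(4m)\big).$$
Apply Jensen's inequality to (8). By the second property, we may use (9) after conditioning on $t(i,l)$. This gives
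$$\Pr[\mathbf a\mid s,p]\ge e^{-n\Gamma-\sum_is_i/8}\prod_{i,l}\lambda_{i,a_{il}}(x).$$

**The probability of success.** Sum over the lists $\mathbf a$ with $x(\mathbf a,p)\in\mathcal E$, and average over $p$ and $s$:
$$\Pr[\text{output}\in\mathcal E]\ge m^{-n}e^{-n\Gamma}\sum_sZ_s\,e^{-\sum_is_i/8}.$$
For every $k>0$,
$$e^{k/8}\big(13\beta/\sqrt k\big)^k\le\big(15\beta/\sqrt k\big)^k\le e^{(15\beta)^2/(2e)}\le e^{42\beta^2}.$$
Lemma 9 now gives
$$\Pr[\text{output}\in\mathcal E]\ge\pi_0:=\exp\!\big(-n(\log m+\Gamma+42\beta^2)\big),$$
which is the claimed bound.

**Finite precision.** Random weights are normalized squares of independent Gaussians. Using $\mathrm{poly}(n,m,1/\varepsilon)$ bits of precision, we can couple a simulation with the ideal procedure so that the following holds except with probability $\pi_0/2$: the simulation produces the same list $\mathbf a$, and rational weights within $\ell_1$-distance $\varepsilon/n$ of each $p_i$.

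In that case no support grows, and each $y_{ia}$ changes by at most $\varepsilon/2$. So the simulation outputs a $2\varepsilon$-well-supported equilibrium with probability at least $\pi_0/2$. Run it with $\varepsilon/2$ in place of $\varepsilon$, test the output exactly, and repeat until the test succeeds. Since $n\log m\le\log N$, the expected time is as claimed. ∎

## 5. Proof of Theorem 3

### Upper bound

We use the following inequality [BLM, Theorem 6.7]. Let $Y$ be a function of independent variables, and let $Y_j$ be its infimum over the $j$th variable. If $\sum_j(Y-Y_j)^2\le v$ always, then $\Pr[Y>\mathbb EY+t]\le e^{-t^2/(2v)}$ for all $t>0$.

Let $\eta=\varepsilon/(2m)$. Let $x$ be an equilibrium of the game in which every action must receive probability at least $\eta$. Each player puts mass at most $m\eta$ on actions that are not best responses, so $x$ is an $\varepsilon/2$-NE.

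Independently round each $x_j$ to a $k$-uniform strategy $X_j$ as follows. Cut $[0,k)$ into intervals of lengths $kx_{jb}$, and let $kX_{jb}$ count the points of a uniformly shifted copy of $\mathbb Z$ in the $b$th interval. Then $\mathbb EX_j=x_j$, and $kX_{jb}$ is the floor or the ceiling of $kx_{jb}$. The hypothesis implies $k\ge2/\eta$, so $X_{jb}\ge\eta/2$.

Fix $i$ and $a$, and let $F=y_{ia}-u_i$. This is the multilinear extension of a function with values in $[-1,1]$, and $\mathbb EF(X)=F(x)\le\varepsilon/2$. Define $F_j(b)$ at the profile $X$, as in §2. By Cauchy–Schwarz, if we replace $X_j$ by another possible value $X_j'$, the squared change in $F$ is
$$\Big(\sum_b(X_{jb}-X'_{jb})F_j(b)\Big)^2\le\frac{2m}{\eta k^2}\sum_bX_{jb}F_j(b)^2 .$$
By (1), we may take $v=4m^2/(\varepsilon k^2)$. Hence
$$\Pr[F(X)>\varepsilon]\le\exp\!\big(-\varepsilon^3k^2/(32m^2)\big)<1/(nm).$$
A union bound over $(i,a)$ proves part 1.

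### Lower bound

For each $k\ge1$ we construct a game with actions $\{0,1\}$ and $2^{O(k^2)}$ players that has no $\frac18$-NE with all denominators at most $k$. Adding dummy players and copies of action $0$ then proves part 2.

Let $\alpha=\frac12+\frac1{4k}$ and $d=(28k)^2$. A fraction with denominator at most $k$ either equals $\frac12$ or differs from it by at least $\frac1{2k}$. So it differs from $\alpha$ by at least $\frac1{4k}$.

**The game.** There are $d$ *main players*, whose actions form a vector $A\in\{0,1\}^d$. For each pair $(\sigma,t)\in\{\pm1\}^d\times\{0,\dots,d\}$ there are $32d$ *observers*. Each of them is paid $1$ if her action equals the indicator of the event $\langle\sigma,A-\alpha\mathbf 1\rangle\ge t$, and $0$ otherwise.

A pair *fires* if more than half of its observers play $1$. Let $\sigma^*$ be the sign vector of a firing pair with the largest $t$, with ties broken in a fixed way. If no pair fires, let $\sigma^*=\mathbf 1$. Main player $j$ is paid $1$ if $A_j=(1-\sigma_j^*)/2$, and $0$ otherwise.

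**Analysis.** Suppose there is a $\frac18$-NE with all denominators at most $k$. Put $v=\mathbb EA-\alpha\mathbf 1$. Then
$$\|v\|_1\ge d/(4k)=7\sqrt d .$$

Call a pair $(\sigma,t)$ *clear* if $|\langle\sigma,v\rangle-t|\ge\sqrt d$. Its *correct answer* is the indicator of $\langle\sigma,v\rangle\ge t$. The variance of $\langle\sigma,A\rangle$ is at most $d/4$. By Chebyshev's inequality, an observer of a clear pair earns at least $3/4$ from the correct answer and at most $1/4$ from the other answer. So she plays the wrong answer with probability at most $1/4$.

By Hoeffding's inequality and a union bound, with probability at least $1-(d+1)2^de^{-4d}\ge0.99$, every clear pair fires exactly when its correct answer is $1$. On this event, the pair $(\operatorname{sign}v,\lfloor\|v\|_1-\sqrt d\rfloor)$ fires, and every firing pair satisfies $\langle\sigma,v\rangle>t-\sqrt d$. Therefore
$$\langle\sigma^*,v\rangle\ge\|v\|_1-3\sqrt d\ge\tfrac47\|v\|_1 .$$
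Taking expectations,
$$\langle\mathbb E\sigma^*,v\rangle\ge\big(0.99\cdot\tfrac47-0.01\big)\|v\|_1>\tfrac12\|v\|_1 .$$
So some main player $j$ has $\operatorname{sign}(v_j)\,\mathbb E\sigma_j^*>\frac12$.

For this player, the payoff of action $0$ minus that of action $1$ is $\mathbb E\sigma^*_j$. If $v_j>0$, her worse action is $1$, and she plays it with probability greater than $\alpha>\frac12$. If $v_j<0$, her worse action is $0$, and she plays it with probability greater than $1-\alpha\ge\frac14$. In both cases she gains more than $\frac18$ by deviating, a contradiction. ∎

## 6. Remaining questions

We do not know whether games with a bounded number of actions admit an algorithm running in time $\mathrm{poly}(N,1/\varepsilon)$. By Remark 8, such an algorithm cannot simply search a list that is independent of the game. We also do not know whether Theorem 2 can be derandomized, or whether its $\log\log m$ factor can be removed.

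## References

- [AB] I. Arieli, Y. Babichenko. Simple approximate equilibria in games with many players. EC 2017. arXiv:1701.07956.
- [BBP] Y. Babichenko, S. Barman, R. Peretz. Empirical distribution of equilibrium play and its testing application. *Math. Oper. Res.*, 2017. arXiv:1310.7654.
- [BLM] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
- [BP] Y. Babichenko, R. Peretz. Approximate Nash equilibria via sampling. arXiv:1307.4934.
- [CCT] X. Chen, Y. Cheng, B. Tang. Well-supported vs. approximate Nash equilibria: query complexity of large games. ITCS 2017.
- [DK] C. Davis, W. M. Kahan. The rotation of eigenvectors by a perturbation. III. *SIAM J. Numer. Anal.*, 1970.
- [DLWZ] X. Deng, N. Li, Z. Wang, J. Zhang. Hardness amplification for approximate Nash equilibrium with constantly many players. arXiv:2610.25608.
- [FK] D. Fudenberg, D. Kreps. Learning mixed equilibria. *Games Econ. Behav.*, 1993.
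- [HKKZ] S. Hirsch, D. Kazaras, M. Khuri, Y. Zhang. Spectral torical band inequalities and generalizations of the Schoen–Yau black hole existence theorem. arXiv:2301.08270.
- [K] N. M. Korobov. The approximate computation of multiple integrals. *Dokl. Akad. Nauk SSSR*, 1959.
- [LMM] R. Lipton, E. Markakis, A. Mehta. Playing large games using simple strategies. EC 2003.
- [M] A. McLennan. The expected number of Nash equilibria of a normal form game. *Econometrica*, 2005.
- [R] A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. FOCS 2016. arXiv:1606.04550.
- [W] E. Witten. Supersymmetry and Morse theory. *J. Differential Geom.*, 1982.
- [WXY] J. Wang, Z. Xie, G. Yu. A proof of Gromov's cube inequality on scalar curvature. arXiv:2105.12054.
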